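\documentclass[fleqn,11pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\HL}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}

\title{Invariant measures and uniqueness of the shock profile for driven lattice gases without attractiveness.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

{\noindent\bf Abstract.} We find all invariant measures of a one-dimensional exclusion process with speed change, when the Bernoulli measures are invariant, the flux is uniformly concave, and a particle can always jump to a vacant right neighbour. The extremal ones are the Bernoulli measures and the translates of one blocking measure. Seen from a shock of any strength between non-degenerate densities, the process has a unique invariant law, which attracts every configuration with the same asymptotic densities. For simple exclusion the classification rests on an order preserving coupling. No such coupling exists here in general, and the proofs use the flux of a conditional entropy.

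\footnotetext[2]{Key words: driven lattice gas, invariant measure, blocking measure, microscopic shock, entropy flux.}

\section{Introduction.}
Our subject is the steady states of a gas of particles on $\Z$, with at most one particle per site and with jump rates depending on the surrounding configuration. For $\eta\in\{0,1\}^{\Z}$ set $(\tau_x\eta)_y=\eta_{x+y}$. Fix an integer $r$, and let $B_v$ be the set of bonds $b=\{u,v\}$ with $v-r\le u<v$. The process $\eta(t)$ has the generator
\[
\mathcal Lf=\sum_v\sum_{b\in B_v}c_b\nabla_bf,\qquad \nabla_bf(\eta)=f(\eta^b)-f(\eta),
\]
where $\eta^b$ is $\eta$ with $\eta_u$ and $\eta_v$ exchanged. The rates $c_b\ge0$ are translation covariant, depend only on the sites of $[v-r,v+r]$, and vanish if $\eta_u=\eta_v$. With $\nu_p$ the Bernoulli measure of density $p$, the current and the flux are
\[
J_x=\sum_{b=\{u,v\}:\,u\le x<v}c_b(\eta)(\eta_u-\eta_v),\qquad j(p)=\int J_0\,d\nu_p .
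\]
The flux is a polynomial with $j(0)=j(1)=0$. We assume throughout that
\begin{itemize}
\item[(A1)] $c_{\{x,x+1\}}(\eta)>0$ whenever $\eta_x=1$ and $\eta_{x+1}=0$,
\item[(A2)] the measures $\nu_p$ are invariant,
\item[(A3)] $j''<0$ on $[0,1]$.
\end{itemize}
An example is the Katz-Lebowitz-Spohn model \cite{KLS} in which a particle jumps from $x$ to a vacant $x+1$ at rate $1+\beta(1-\eta_{x-1}-\eta_{x+2})$. Here $j(p)=p(1-p)(1+\beta(1-2p))$, and the assumptions hold for $|\beta|<1/3$. For $\beta\neq0$ the model is not attractive, i.e. it does not preserve the stochastic order.

The first problem is to find all invariant probability measures, translation invariant or not. The countable sets
\[
\Omega_n=\Big\{\eta:\ \sum_{x\le n}\eta_x=\sum_{x>n}(1-\eta_x)<\infty\Big\},\qquad n\in\Z,
\]
are preserved by the dynamics. An invariant measure on one of them is called a blocking measure.

The second problem concerns shocks. For $\rho_-<\rho_+$, denote by $\Omega^*$ the set of configurations with
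\[
\lim_{n\to\infty}\frac1n\sum_{x=1}^n\eta_{\pm x}=\rho_\pm .
\]
Fix an irrational $\rho^*\in(\rho_-,\rho_+)$. The function of $x\in\Z$ whose increment from $x-1$ to $x$ is $\rho^*-\eta_x$ has a unique maximum point $X(\eta)$, the position of the shock. Set $\hat\eta=\tau_{X(\eta)}\eta$. The process seen from the shock, $\hat\eta(t)$, is Markov on $\hat\Omega=\Omega^*\cap\{X=0\}$. Let $\nu^*$ be the product measure with density $\rho_-$ on $x\le0$ and $\rho_+$ on $x>0$.

\begin{theorem}\label{th1}
Each $\Omega_n$ carries exactly one invariant probability measure $\pi_n$. The extremal invariant probability measures are precisely $\nu_p$, $0\le p\le1$, and $\pi_n$, $n\in\Z$.
\end{theorem}

\begin{theorem}\label{th2}
Let $0<\rho_-<\rho_+<1$. The process $\hat\eta(t)$ has a unique invariant probability measure $\mu^*$ on $\hat\Omega$. For every initial configuration in $\Omega^*$, the law of $\hat\eta(t)$ converges weakly to $\mu^*$ as $t\to\infty$.

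Moreover, $\mu^*$ has finite relative entropy with respect to $\nu^*$. There are $C,\delta>0$ such that, for all $k\ge1$, the restrictions of $\mu^*$ and $\nu_{\rho_\pm}$ to the half-line $\{\pm x\ge k\}$ are at total variation distance at most $Ce^{-k^\delta}$.
\end{theorem}

{\noindent\bf Remarks.}\\
The closest earlier result to Theorem \ref{th1} is the classification for simple exclusion, where the rates do not depend on the surroundings. It is due to Liggett \cite{L} for nearest neighbour jumps, and to Bramson, Liggett and Mountford \cite{BLM} for finite range jumps, with the blocking measures constructed in \cite{BM}. These classifications compare ordered copies of the process. To our knowledge, no classification was available for a general class of non-attractive driven gases, nor for the example above.

Theorem \ref{th2} does not depend in an essential way on the choice of $X$, since $\hat\Omega$ is just $\Omega^*$ modulo translations; compare \cite{DGLS}. Our exponent $\delta$ is small, whereas the approach to $\rho_\pm$ is exponential in the solvable case \cite{DLS}. Non-concave fluxes and non-product equilibria are not treated.

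\medskip
An invariant measure seen from the shock was constructed for nearest neighbour simple exclusion in \cite{FKS}, \cite{F}, and computed in \cite{DLS}. For special rates and densities, other models have explicit product shocks (\cite{KJS}, \cite{BFKR}). Lattice gases with (A2) are studied in equilibrium in \cite{QV}. Euler limits are obtained in \cite{R} for attractive systems, by the method of \cite{Y} for smooth solutions, and in \cite{FT} with a diverging microscopic viscosity.

Several known ideas enter the proofs. Holley and Stroock \cite{HS} bounded the entropy production by a boundary flux in order to identify the invariant measures of reversible systems. Decay at spatial infinity is deduced from a weighted balance for an entropy flux in kinetic half-space problems (\cite{BCN}, \cite{AN}). Exponentials of the height were used by G\"artner \cite{G}. The inequality $K_1\ge0$ in Section 3 is the one by which a single entropy selects the viscosity solution in \cite{DOW}. The change of speed in Section 4 adapts the argument of Mountford \cite{M} and of Ram\'\i rez and Varadhan \cite{RV}.

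\medskip
Section 2 derives the entropy balance and identifies its flux. Section 3 deduces estimates for the height function. Theorem \ref{th2} is proved in Section 4, and Theorem \ref{th1} in Section 5.

\section{The entropy flux.}
The positive constants $C,c,\delta$ may change from line to line. They depend on the rates and, when a shock is considered, on $\rho_\pm$ and $\rho^*$.

The height $h(x,t)$ is defined by $h(0,0)=0$, by $h(x-1,t)-h(x,t)=\eta_x(t)$, and by letting $h(x,t)-h(x,0)$ be the net number of jumps across $x+\frac12$. It is interpolated linearly in $x$. The construction of the process from Poisson clocks gives two standard facts. First, a discrepancy between two copies travels a distance $n\ge Ct$ in time $t$ with probability at most $Ce^{-cn}$. Second, for each $c>0$ there is $C$ such that, with probability at least $1-Ce^{-t}$,
\begin{equation}\label{speed}
|h(x,t')-h(x,0)|\le Ct+c|x|,\qquad x\in\R,\ t'\le t .
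\end{equation}
In particular asymptotic densities are conserved.

Entropies are computed on $[-M,M]$, for the process in which only the bonds of $B_v$ with $|v|\le M-r$ are active. The initial law is restricted to $[-M,M]$ and mixed with an arbitrarily small amount of the uniform law, so that all configurations have positive probability at all times. In this process the height is a function of the configuration, $h_x={\rm const}+\sum_{x<y\le M}\eta_y$.

Fix a reference density $\rho\in(0,1)$ and set $L=1+|\log\rho(1-\rho)|$. For the law at time $t$, define
\[
\F_x=\sigma(\eta_y,\,y>x),\qquad p_x=\P(\eta_x=1|\F_x),\qquad
l_x=\eta_x\log\frac{p_x}{\rho}+(1-\eta_x)\log\frac{1-p_x}{1-\rho}.
\]
Then $\E[l_x|\F_x]=H(p_x)$, where
\[
H(p)=p\log\frac p\rho+(1-p)\log\frac{1-p}{1-\rho}.
\]
The corresponding macroscopic entropy flux is $Q(p)=\int_\rho^pH'j'$. The dissipation at $v$ is
\[
d_v=\sum_{b\in B_v}c_b\,\psi(Z_b),\qquad Z_b=\exp\sum_{x=v-r}^v\nabla_bl_x,\qquad \psi(s)=s-1-\log s\ge(\sqrt s-1)^2 .
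\]
Here $Z_b$ is the ratio of the probabilities of $\eta^b$ and $\eta$ restricted to $[v-r,M]$.

A weight of scale $m\geq1$ is a family $a_x=\exp(\theta h_x+w_x(t))$, with $w$ deterministic, $|\theta|\le1/m$ and $|w_{x+1}-w_x|\le2/m$. Note that $a_x$ is $\F_x$-measurable. The weighted entropy is
\[
S(t)=\sum_x\E\,a_xl_x=\sum_x\E\,a_xH(p_x).
\]
The first part of the next lemma is the divergence condition of \cite{QV}.

\begin{lemma}\label{Lg}
There is a local function $g$, with $\int g\,d\nu_\rho=0$, such that $g_v=g\circ\tau_v$ satisfies
\[
G_v:=\sum_{b\in B_v}\nabla_bc_b=g_v-g_{v-1}.
\]
Under $\nu_p$, $g_v$ is uncorrelated with the local functions of the sites $y>v$. Its mean $\bar g(p)$ satisfies $Q=H'j-\bar g$.
\end{lemma}

\begin{proof}
Exchanges preserve $\nu_p$, so for local $f$,
\begin{equation}\label{adj}
\int G_vf\,d\nu_p=\sum_{b\in B_v}\int c_b\nabla_bf\,d\nu_p .
\end{equation}
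Take $p=\frac12$ and $f=\prod_{x\in A}(2\eta_x-1)$, and sum over $v$. By (A2), the coefficients of $G_0$ in this basis sum to zero over the translates of each finite $A\ne\emptyset$. Also $G_0$ has mean zero. This gives $g$.

Write $g_v=g_{v-n}+\sum_{v-n<v'\le v}G_{v'}$ with $n$ large. By (\ref{adj}),
\[
{\rm Cov}_p(g_v,f)=\sum_{v'\le v}\sum_{b\in B_{v'}}\int c_b\nabla_bf\,d\nu_p .
\]
This vanishes if $f$ depends only on sites $y>v$. If $f$ is the number of particles in a large interval around $v$, the identity reads $p(1-p)\bar g'(p)=j(p)$. Hence $(H'j-\bar g)'=H'j'$.
\end{proof}

Fix $R\ge2r$ such that $g_0$ and $J_0$ depend only on $[-R,R]$. Set $\G_v=\F_{v+R}$ and $q_v=p_{v+R}$. Let $\kappa_v$ be the conditional law of $\eta$ on $[v-R,v+R]$ given $\G_v$, and let $\omega_v$ be its total variation distance from $\nu_{q_v}$. Finally set
\[
D_v=\sum_{v\le v'\le v+r}\E[d_{v'}|\G_v],\qquad \bar\eta_x^\ell=\frac1\ell\sum_{x-\ell<y\le x}\eta_y .
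\]

\begin{lemma}\label{Losc}
For $\ell\ge1$, and for a weight of scale $m\ge\ell$,
\begin{align}
&\E\big(p_x-\E[\bar\eta_x^\ell|\F_x]\big)^2\le C\ell\sum_{x-\ell<y\le x}\E\,d_y,\label{block}\\
&\sum_v\E\,a_v\omega_v^2\le\frac C\ell\sum_x\E\,a_x(p_x-\rho)^2+C\ell^2\sum_x\E\,a_xd_x.\label{osc}
\end{align}
\end{lemma}

\begin{proof}
Let $P_{10}$ and $P_{01}$ be the conditional probabilities, given $\F_y$, of these two patterns on $\{y-1,y\}$. By (A1) and Jensen's inequality,
\[
\E[d_y|\F_y]\ge cP_{10}\,\psi(P_{01}/P_{10})\ge c(P_{01}-P_{10})^2=c\,\E[\eta_y-\eta_{y-1}|\F_y]^2 .
\]
Telescoping gives, for $z\le x\le z+\ell$,
\begin{equation}\label{tel}
\big(p_x-\E[\eta_z|\F_x]\big)^2\le C\ell\sum_{z<y\le x}\E[d_y|\F_x],
\end{equation}
and (\ref{block}) follows.

The sequence $x\mapsto\E[\eta_z|\F_x]$, $x\ge z$, is a backward martingale starting from $p_z$. Orthogonality of its increments, together with (\ref{tel}), yields
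\[
\sum_{z\le x<z+\ell}\E[(p_x-p_{x+1})^2|\F_{z+\ell}]\le\E\Big[3(p_z-\rho)^2+C\ell^2\sum_{z<y\le z+\ell}d_y\,\Big|\,\F_{z+\ell}\Big].
\]
Multiply by $a_{z+\ell}/\ell$, take expectations and sum over $z$. The weights at sites within distance $\ell$ are comparable. So $\sum_x\E\,a_x(p_x-p_{x+1})^2$ is bounded by the right side of (\ref{osc}). Finally, coupling the sites one at a time from the right gives $\omega_v\le\sum_{|x-v|\le R}\E[\,|p_x-q_v|\,|\G_v]$.
\end{proof}

A local expression at $v$ is a finite sum of terms
\[
f,\qquad f\,l_x,\qquad f\,c_b\,l_x(\eta^b),
\]
where $f$ is a bounded function of the sites $[v-R,v+R]$, $b\in B_{v'}$, $v\le v'\le v+r$ and $v'-r\le x\le v'$. For such a sum $\Phi$, let $\Phi[p]$ be its mean when the law is $\nu_p$. In that case $l_x=H(p)+H'(p)(\eta_x-p)$.

\begin{lemma}\label{Lrep}
For a local expression $\Phi$ at $v$, with $C$ independent of $\rho$,
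\[
\E[\,|\Phi|\,|\G_v]\le C(L+D_v),\qquad \big|\E[\Phi|\G_v]-\Phi[q_v]\big|\le C(L\sqrt{\omega_v}+D_v).
\]
\end{lemma}

\begin{proof}
In terms of the marginals of $\kappa=\kappa_v$,
\[
l_x=\log\kappa(\eta_{\ge x})-\log\kappa(\eta_{>x})-\log\nu_\rho(\eta_x).
\]
Replace each $\log\kappa$ by $\log\max(\kappa,\zeta)$, where $0<\zeta\le1$. Since $s\log_+(\zeta/s)\le\zeta$, the terms $fl_x$ change by at most $C\zeta$ in $L^1(\kappa)$.

For the terms with $\eta^b$, put $s=\kappa(\eta_{\ge v'-r})$. The marginals evaluated at $\eta^b$ are at least $Z_bs$, and
\[
\log_+\frac{\zeta}{Z_bs}\le\psi(Z_b)+\log_+\frac{e\zeta}s .
\]
So the total change is at most $C(\zeta+D_v)$. The choice $\zeta=1$ gives the first bound.

For the law $\nu_{q_v}$ the change is at most $C\zeta$, because then $Z_b=1$. The mean of the truncated expression is a Lipschitz function of $\kappa$ with constant $C(L+1/\zeta)$. The choice $\zeta=\sqrt{\omega_v}$ gives the second bound.
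\end{proof}

Sums over sites are written as if there were no boundary. The terms neglected in this way lie within a distance of $\pm M$ that does not depend on $M$. By $\omega_v\le1$ and the first bound of Lemma \ref{Lrep}, each adds at most $C\,\E\,a_v(L+d_v/m)$ to $S'$. The part with $d_v$ is absorbed by the dissipation for $m$ large. The rest is negligible, since all our weights decay exponentially in $|x|$.

\begin{lemma}\label{Lbal}
It holds that
\[
S'(t)\le\sum_v\E\big[(\partial_ta_v)H(p_v)-a_vd_v+\Gamma_v\big],
\]
where
\[
\Gamma_v=(a_v-a_{v+1})g_v+\sum_{b\in B_v}c_b\sum_{x=v-r}^v\nabla_b\big((a_x-a_v)l_x\big).
\]
\end{lemma}

\begin{proof}
Since $\E[\partial_tl_x|\F_x]=0$,
\[
S'=\sum_x\E(\partial_ta_x)H(p_x)+\sum_{x,v}\sum_{b\in B_v}\E\,c_b\nabla_b(a_xl_x).
\]
The terms with $x>v$ vanish. If $x<v-r$, then $\nabla_ba_x=0$ and $c_ba_x$ is $\F_x$-measurable. Moreover $-\E[\nabla_bl_x|\F_x]$ is the relative entropy of the Bernoulli law with parameter $p_x(\eta)$ with respect to that with parameter $p_x(\eta^b)$. So these terms are nonpositive, and we drop them.

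In the remaining terms write $a_x=a_v+(a_x-a_v)$, and note that $\nabla_ba_v=0$. The part with $a_v$ is
\[
\sum_{b\in B_v}\E\,a_vc_b\log Z_b=\sum_{b\in B_v}\E\,a_vc_b(Z_b-1)-\E\,a_vd_v=\E\,a_vG_v-\E\,a_vd_v,
\]
by the change of variables $\eta\to\eta^b$. Use Lemma \ref{Lg} and sum by parts.
\end{proof}

For a deterministic weight, i.e. $\theta=0$, a rearrangement gives $\sum_v\Gamma_v=\sum_z(a_{z+1}-a_z)W_z$, with
\[
W_z=-g_z-\sum_{z<v\le z+r}\sum_{b\in B_v}c_b\sum_{x=v-r}^z\nabla_bl_x .
\]
The microscopic entropy flux is $\W_z=\E[W_z|\G_z]$, and the balance becomes
\begin{equation}\label{bal}
S'(t)\le\sum_z\E\big[(\partial_ta_z)H(p_z)+(a_{z+1}-a_z)\W_z-a_zd_z\big].
\end{equation}

\begin{lemma}\label{Lflux}
With constants depending on $\rho$, for every $\eps>0$,
\begin{align}
|\W_z-Q(q_z)|&\le C(\sqrt{\omega_z}+D_z),\label{flux1}\\
|\W_z-Q(q_z)|&\le\eps(q_z-\rho)^2+C_\eps(\omega_z^2+D_z).\label{flux2}
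\end{align}
\end{lemma}

\begin{proof}
We have $W_z[p]=-\bar g(p)+H'(p)j(p)=Q(p)$, so (\ref{flux1}) follows from Lemma \ref{Lrep}.

The flux $\W_z$ is a function of $\kappa_z$, smooth near $\nu_\rho$. We show that its differential at $\nu_\rho$ is zero. Let $\langle\cdot\rangle$ denote the mean under $\nu_\rho$, let $\langle f\rangle=0$, and let $f_x$ be the conditional mean of $f$ given the sites $y\ge x$. At $\nu_\rho$ all $l_x$ vanish, and the derivative of $l_x$ in the direction $f\nu_\rho$ is $f_x-f_{x+1}$. So the derivative of $\W_z$ is
\[
-\langle g_zf\rangle-\sum_{z<v\le z+r}\langle G_v(f_{v-r}-f_{z+1})\rangle ,
\]
by (\ref{adj}). Since $G_v$ depends only on sites $y\ge v-r$, we may replace $f_{v-r}$ by $f$, and then extend the sum to all $v>z$. The sum telescopes, and the result is $-\langle g_zf_{z+1}\rangle$. This is zero by Lemma \ref{Lg}.

Hence there is $c>0$ such that $|\W_z-Q(q_z)|\le C\omega_z(\omega_z+|q_z-\rho|)$ when $\omega_z+|q_z-\rho|\le c$. This gives (\ref{flux2}) in that region. Outside it, $\sqrt{\omega_z}\le\eps(q_z-\rho)^2+C_\eps\omega_z^2$, and (\ref{flux1}) applies.
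\end{proof}

In Sections 4 and 5 we let $M\to\infty$. The finite processes converge locally to the infinite one. For $\Phi$ continuous and convex, $\E\,\Phi(p_x)$ is the increasing limit of the same quantity with the conditioning restricted to finitely many sites. It is therefore lower semicontinuous in the law, and it does not increase when the initial law is restricted to $[-M,M]$.

\section{The height function.}
We first compare the height with a plane, using a weight that depends on the height itself.

\begin{lemma}\label{Lplane}
Let $n$ be a large integer, $\rho\in[0,1]$ and $t\le n$. If the initial configuration satisfies $\pm(h(x,0)+\rho x)\le E$ for $|x|\le n^2$, then
\[
\P\big(\pm(h(0,t)-j(\rho)t)>E+3n^{0.99}\big)\le Ce^{-n^{1/3}}.
\]
\end{lemma}

\begin{proof}
By finite speed of propagation we may work with $M=n^2$. At the price of an error $O(1)$ we may assume $n^{-2}\le\rho\le1-n^{-2}$. Add a constant to $h$ so that $E=0$. Set $\eps=n^{-1/100}$, so that $L\le1/\eps$, and
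\[
\theta=\pm\eps^{60},\qquad a_x=\exp\big(\theta(h_x+\rho x-j(\rho)t)-|\theta|\eps t-|\theta|\eps^5|x|\big).
\]
Near $\pm M$ this is at most $\exp(Cn-n^{1.3})$. For $v-r\le x\le v$,
\[
a_x/a_v=1+\theta\sum_{x<y\le v}(\eta_y-\rho)+O(|\theta|\eps^5).
\]
So the main part of $\Gamma_v$ is $\theta a_{v+R}\Phi_v$, with the local expression
\[
\Phi_v=(\eta_{v+1}-\rho)g_v+\sum_{b\in B_v}c_b\nabla_b\sum_{v-r\le x<y\le v}(\eta_y-\rho)l_x .
\]
To compute $\Phi_v[p]$, write $l_x=H'(p)(\eta_x-\rho)+H(p)-(p-\rho)H'(p)$. The sum $\sum_{x<y}(\eta_x-\rho)(\eta_y-\rho)$ is invariant under exchanges. The sum $\sum_{x<y}(\eta_y-\rho)$ changes by the displacement of the jumping particle, whose mean rate is $j(p)$. With Lemma \ref{Lg},
\[
\Phi_v[p]=(p-\rho)\bar g+\big(H-(p-\rho)H'\big)j=Hj-(p-\rho)Q .
\]
Set $S_0=\sum_x\E\,a_x$. We have $\mathcal La_x=a_x(\theta J_x+O(\theta^2))$ and $J_x[p]=j(p)$. Also, since $\sum_x(a_{x-1}-a_x)$ telescopes, $\sum_x\E\,a_x(p_x-\rho)=O(\eps^5S_0)$. Lemmas \ref{Lrep} and \ref{Lbal} therefore give
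\begin{align*}
S'&\le\sum_x\E\,a_x\big(\theta K_1(p_x)-|\theta|\eps H(p_x)-d_x\big)+\mathcal R,\\
S_0'&\le\sum_x\E\,a_x\big(-\theta K_2(p_x)-|\theta|\eps\big)+\mathcal R,
\end{align*}
where
\begin{align*}
K_1(p)&=H(p)(j(p)-j(\rho))-(p-\rho)Q(p),\\
K_2(p)&=j(\rho)+j'(\rho)(p-\rho)-j(p),\\
\mathcal R&=C|\theta|\sum_v\E\,a_v\big(L\sqrt{\omega_v}+L\eps^5+d_v\big).
\end{align*}
Use $\sqrt\omega\le\eps^5+\eps^{-15}\omega^2$, and (\ref{osc}) with $\ell=\lceil\eps^{-20}\rceil$. Then
\[
\mathcal R\le C|\theta|\eps^4S_0+C\eps^4\sum_x\E\,a_xd_x .
\]
Since $H'$ increases and $j'$ decreases,
\[
K_1(p)=-\frac12\int_\rho^p\!\!\int_\rho^p(H'(y)-H'(z))(j'(y)-j'(z))\,dy\,dz\ge0 .
\]
Also $K_2\ge0$, and $K_1,K_2\le CH$ because $H\ge2(p-\rho)^2$. Take $(A,B)=(\eps^3,1)$ if $\theta>0$, and $(A,B)=(1,\eps^2)$ if $\theta<0$. In both cases, using $H\le L\le1/\eps$,
\[
\theta(AK_1-BK_2)-|\theta|\eps(AH+B)\le-|\theta|\eps^3 .
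\]
Thus $\mathcal R$ is absorbed and $AS+BS_0$ is nonincreasing. Initially $a_x\le e^{-\eps^{65}|x|}$, so $\E\,a_0(t)\le C\eps^{-68}$. By Markov's inequality, a deviation larger than $2\eps n$ has probability at most $C\eps^{-68}\exp(-\eps^{61}n)$.
\end{proof}

Set $\Psi(x,t)=\max_{0\le p\le1}(tj(p)-px)$. Its gradient is $(-p,j(p))$ at the maximizer. By (A3), this gradient is Lipschitz with constant $C/t_0$ on $t\ge t_0$. For $f$ with slopes in $[-1,0]$, the Hopf-Lax evolution is
\[
\HL_tf(x)=\min_y\big(f(y)+\Psi(x-y,t)\big)=\min_{0\le p\le1}\big(f(x-tj'(p))+t(j(p)-pj'(p))\big).
\]
It satisfies $(\HL_tf)''\le C/t$. At points of differentiability, $-(\HL_tf)'$ is the minimizing $p$. With $V=1+2\max|j'|$, the value $\HL_tf(x)$ depends only on $f$ on $[x-Vt,x+Vt]$.

\begin{lemma}\label{LHL}
Let $\delta_0=10^{-3}$. For every initial configuration, $T\ge2$, $t\le T$ and $x\in\R$,
\[
\P\big(|h(x,t)-\HL_th(\cdot,0)(x)|>CT^{1-\delta_0}\big)\le Ce^{-T^{\delta_0}}.
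\]
\end{lemma}

\begin{proof}
We may take $x\in\Z$ and $T$ large. Set $u=\HL_th(\cdot,0)(x)$, let $y_0$ be a minimizing $y$, and set $t_0=\sqrt T$. Consider the barriers
\[
\Psi_+(y,s)=h(y_0,0)+\Psi(y-y_0,s+t_0),\qquad \Psi_-(y,s)=u-\Psi(x-y,t+t_0-s).
\]
Since $\Psi(y,s)\ge\max(0,-y)$ and $0\le\partial_s\Psi\le C$, we have $\Psi_-\le h\le\Psi_+$ at time $0$, and $|\Psi_\pm(x,t)-u|\le Ct_0$.

Let $n=\lfloor T^{1/10}\rfloor$. On a box of width $2n^2$ and duration $n$, each barrier is within $Cn^4/t_0\le C$ of a plane with gradient $(-p,j(p))$. Divide $[0,t]$ into $N=\lceil T/n\rceil$ equal steps. By Lemma \ref{Lplane}, the Markov property and induction, after $i$ steps $\pm(h-\Psi_\pm)\le Cin^{0.99}$ on $|y-x|\le(N-i)n^2$. The exceptional events have total probability at most $CN^2n^2e^{-n^{1/3}}$, and $Nn^{0.99}\le CT^{1-\delta_0}$.
\end{proof}

In the rest of this section $0\le\rho_-<\rho_+\le1$. We say that $f$ has a $(\gamma,E)$-shock at $Y$ on a set $U\subset\R$ if
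\[
|f(x)-f(y)-\rho_\pm(y-x)|\le\gamma(y-x)+E
\]
for every interval $[x,y]\subset U$ lying to the right $(+)$ or to the left $(-)$ of $Y$.

\begin{lemma}\label{Ldet}
Let $f$ have a $(\gamma,\eps T)$-shock at $Y$ on $U\supset[Y-2VT,Y+2VT]$, with $\gamma$ and $\eps$ small enough. Then $\HL_Tf$ has a $(\gamma+C\sqrt\eps,0)$-shock at some $Y'$ with $|Y'-Y|\le VT$, on $U'=\{x:[x-VT,x+VT]\subset U\}$.
\end{lemma}

\begin{proof}
Let $p$ be a minimizer for $x\in U'$, and set $y=x-Tj'(p)$. For $p'\in[0,1]$ and $y'=x-Tj'(p')$, minimality gives
\[
f(y')-f(y)-p'(y-y')\ge T\big(j(p)+j'(p)(p'-p)-j(p')\big)\ge cT(p-p')^2 .
\]
Suppose $y\le Y$. If $p>p'=\rho_-+\gamma$, then $y'<y$ and the left side is at most $\eps T$. If $p<p'=\rho_--\gamma$, then $y'>y$ and the left side is at most $2\eps T$, since $\rho_+>\rho_-$. So $|p-\rho_-|\le\gamma+C\sqrt\eps$. In the same way $|p-\rho_+|\le\gamma+C\sqrt\eps$ if $y\ge Y$.

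The first case occurs for $x\le Y-VT$, and the second for $x\ge Y+VT$. Since $(\HL_Tf)''\le C/T$, the density $p$ cannot jump downwards as $x$ increases. Hence there is a single transition point.
\end{proof}

Write $X_t=X(\eta(t))$. It is the maximum point of $\tilde h(x,t)=h(x,t)+\rho^*x$.

\begin{lemma}\label{Lsharp}
Let $\eta(0)\in\Omega^*$, and let $\Lambda=(z,z+n]$ with integers $z\ge0$ (sign $+$) or $z\le-n$ (sign $-$). The probability that one of the inequalities
\[
\Big|\frac1n\sum_{x\in\Lambda}\hat\eta_x(t)-\rho_\pm\Big|\le Cn^{-\delta},\qquad
\sup_{t-n\le t'\le t}|X_{t'}-X_t|\le Cn,\qquad |X_t|\le Ct
\]
fails has upper limit at most $Ce^{-n^\delta}$ as $t\to\infty$. The constants do not depend on $\eta(0)$ or $z$.
\end{lemma}

\begin{proof}
Let $n$ be large. For $t$ large we can choose $\vartheta\in[1-\delta_0/2,1-\delta_0/4]$ and $N$ such that the scales $s_k=t^{\vartheta^k}$, $0\le k\le N$, end with $s_N=n$. For $k<N$,
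\[
s_{k+1}\le s_k/2,\qquad s_k^{1-\delta_0}\le s_{k+1}^{1-\delta_0/2}.
\]
Set $s_{N+1}=0$ and $t_k=t-s_k$. Let $A\ge4V$ be a constant fixed below.

We construct points $Y_k$, determined at time $t_k$, such that $h(\cdot,t_k)$ has a $(\gamma_k,\eps_ks_k)$-shock at $Y_k$ on
\[
U_k=Y_k+\{0,z\}+[-As_k,As_k],\qquad k\le N .
\]
Start with $Y_0=0$, $\gamma_0=0$, and $\eps_0=o(1)$ as $t\to\infty$. Apply Lemma \ref{LHL} from time $t_k$, and Lemma \ref{Ldet}. Except with probability $Cs_k\exp(-s_k^{\delta_0})$, the function $h(\cdot,t_{k+1})$ has a $(\gamma_{k+1},Cs_k^{1-\delta_0})$-shock at some $Y_{k+1}$ on
\[
U_k'=Y_k+\{0,z\}+[-(A-V)s_k,(A-V)s_k],
\]
where $|Y_{k+1}-Y_k|\le Vs_k$ and $\gamma_{k+1}=\gamma_k+C\sqrt{\eps_k}$. For $k<N$ we have $U_{k+1}\subset U_k'$, and we can take $\eps_{k+1}=Cs_{k+1}^{-\delta_0/2}$. So $\gamma_k\le o(1)+Cn^{-\delta_0/4}$ for all $k$, and the induction continues up to time $t$.

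It remains to locate $X$. Set $c_0=\frac12\min|\rho^*-\rho_\pm|$. At time $t_k$, $k\le N$,
\[
\tilde h(x,t_k)\le\tilde h(Y_k,t_k)-c_0|x-Y_k|+s_k .
\]
This holds for all $x$ if $k=0$, and for $|x-Y_{k-1}|\le(A-V)s_{k-1}$ if $k\ge1$. Apply (\ref{speed}) with $c=c_0/2$, from time $t_k$ and centred at $Y_k$. Except with probability $Ce^{-s_k}$, if $t_k\le t'\le t$ and $X_{t'}$ lies in the range just given, then $|X_{t'}-Y_k|\le C_1s_k$. The constant $C_1$ does not depend on $A$. Choose $A=C_1+4V$. By induction, $|X_{t'}-Y_k|\le C_1s_k$ for all $k\le N$ and $t'\in[t_k,t]$.

The cases $k=N$ and $k=0$ give the last two inequalities. The shock property at time $t$ on $U_N'$ now gives $|X_t-Y_{N+1}|\le Cn^{1-\delta_0}$, and then the first inequality.
\end{proof}

\section{The shock problem.}
Here we prove Theorem \ref{th2}. We begin with the behaviour at infinity of an invariant measure, and then turn to existence and uniqueness.

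Let $0\le\rho_-<\rho_+\le1$, and start the process from a measure $\mu$ on $\hat\Omega$ which is invariant for $\hat\eta(t)$. By Lemma \ref{Lsharp}, for all $\Lambda$ as there,
\begin{equation}\label{dens}
\mu\Big(\Big|\frac1n\sum_{x\in\Lambda}\eta_x-\rho_\pm\Big|>Cn^{-\delta}\Big)\le Ce^{-n^\delta}.
\end{equation}
Set $w(x,t)=\min_\pm(j(\rho_\pm)t-\rho_\pm x)$, so that $w(\cdot,t)=\HL_tw(\cdot,0)$. Its corner is at $\sigma t$, where
\[
\sigma=\frac{j(\rho_+)-j(\rho_-)}{\rho_+-\rho_-}<j'(\rho_-).
\]
Let $n\ge\max(t,2)$. The following holds with probability at least $1-Ce^{-n^\delta}$. By (\ref{dens}), used for the lengths above $\sqrt n$, we have $|h(x,0)-w(x,0)|\le C(n+|x|)^{1-\delta}$ for all $x$. By (\ref{speed}), $|X_t|\le Cn$. By Lemma \ref{LHL}, $|h(x,t)-w(x,t)|\le Cn^{1-\delta}$ for $|x|\le Cn$. Hence
\begin{equation}\label{tube}
\P\big(|X_t-\sigma t|>Cn^{1-\delta}\big)\le Ce^{-n^\delta},\qquad n\ge\max(t,2).
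\end{equation}

\begin{lemma}\label{Lent}
Let $0<\rho_-<\rho_+<1$, and let $\mu$ be as above. With the reference density $\rho=\rho_-$, set $e_y=\int H(p_y)\,d\mu$. Then
\[
\sum_{y\le-k}e_y\le Ce^{-k^\delta}.
\]
\end{lemma}

\begin{proof}
Fix $V_1\in(\sigma,j'(\rho))$. Since $Q/H\to j'(\rho)$ as $p\to\rho$, there are $c_1,\gamma>0$ with
\begin{equation}\label{sign}
V_1H(p)-Q(p)\le-c_1(p-\rho)^2+C\,1_{\{|p-\rho|>\gamma\}} .
\end{equation}
Let $k$ be large, and set $m=\sqrt k$, $T=k/(2(V_1-\sigma))$ and $\chi(s)=1/(1+e^s)$. Let $m'\ge k$ be a parameter which will tend to infinity. Define
\[
a_x(t)=e^{(x+Vt)/m'}\chi\Big(\frac{x+k-V_1t}m\Big),\qquad
\alpha_x(t)=\frac1m\,e^{(x+Vt)/m'}|\chi'|\Big(\frac{x+k-V_1t}m\Big).
\]
Both are weights of scale $m$, and $\alpha_x\le a_x/m$. For $t\le T$, the quantities $a_x$, $\sum_x\alpha_x$ and $\sum_xa_x/m'$ are bounded by $C$. Moreover,
\[
\partial_ta_x=V_1\alpha_x+Va_x/m',\qquad a_{x+1}-a_x=-\alpha_x+O(\alpha_x/m+a_x/m').
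\]

\emph{The balance in a fixed frame.} Insert these relations in (\ref{bal}). The leading term is $\sum_z\alpha_z\E(V_1H(q_z)-\W_z)$. Use (\ref{sign}), the bound $H+|Q|\le C(p-\rho)^2$, and (\ref{flux2}) with $\eps=c_1/4$. Then apply (\ref{osc}) to the weights $\alpha$ and $a$, with a large fixed $\ell$. The terms $\alpha_x(p_x-\rho)^2$ are absorbed by the first term of (\ref{sign}), and the terms $\alpha_xd_x$ and $a_xd_x/m'$ by the dissipation. This leaves
\[
S'\le C\sum_x\alpha_x\P(|p_x-\rho|>\gamma)+\frac C{m'}\sum_xa_x\E(p_x-\rho)^2-\frac12\sum_xa_x\E\,d_x .
\]
Apply (\ref{block}) with $\ell=\lfloor m^{1/3}\rfloor$ in the first sum, together with Markov's inequality. Apply it with $\ell'=\lfloor m'^{1/3}\rfloor$ in the second sum. The errors are again absorbed by the dissipation, and so
\begin{equation}\label{ST}
S(T)-S(0)\le C\int_0^T\sum_x\Big(\alpha_x\P\big(|\bar\eta_x^\ell-\rho|>\gamma/4\big)+\frac{a_x}{m'}\E(\bar\eta_x^{\ell'}-\rho)^2\Big)dt .
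\end{equation}
Letting $M\to\infty$ as at the end of Section 2, this holds for the infinite process.

The sites $x>\sigma t-k/4$ have total weight $\sum a_x\le Ce^{-c\sqrt k}$, because $V_1t-k\le\sigma t-k/2$. For the other sites, use (\ref{tube}), and sum (\ref{dens}) over the possible values of $X_t$ with $|X_t-\sigma t|\le k/8$. It follows that the first term in (\ref{ST}) contributes at most $Ce^{-k^\delta}$.

Likewise, for any $N$ and $x\le-N$,
\[
\E(\bar\eta_x^{\ell'}-\rho)^2\le\P(|X_t|>N)+CN\ell'^{-\delta}.
\]
So the second term tends to $0$ as $m'\to\infty$, and
\begin{equation}\label{ST2}
S(T)\le\sum_ya_y(0)e_y+Ce^{-k^\delta}+o(1).
\end{equation}

\emph{Return to the frame of the shock.} We now work at time $T$, and write $X=X_T$. Set
\[
\tilde p_x=\P(\eta_x=1|\F_x,X),\qquad \beta_y=e^{y/m'}\chi\Big(\frac{y+3k/4}m\Big).
\]
The law of $\tau_X\eta(T)$ is $\mu$, and $H$ is convex. Hence
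\[
\sum_y\beta_ye_y\le\sum_x\E\,\beta_{x-X}H(\tilde p_x).
\]
If $|X-\sigma T|\le k/8$, then $\beta_{x-X}\le a_x(T)$ for all $x$. Otherwise $\sum_x(\beta_{x-X}-a_x(T))_+\le C|X-\sigma T|$, since $\beta$ has bounded total variation. By (\ref{tube}),
\begin{equation}\label{repin}
\sum_y\beta_ye_y\le S(T)+\sum_xa_x(T)I_x+Ce^{-k^\delta},\qquad I_x=\E H(\tilde p_x)-\E H(p_x).
\end{equation}
Here $I_x\le\log2$ is the conditional mutual information of $\eta_x$ and $X$ given $\F_x$. Let $x_0=\lfloor\sigma T-k/4\rfloor$. The sites $x>x_0$ contribute at most $Ce^{-c\sqrt k}$.

By the chain rule, $\sum_{x\le x_0}I_x$ is at most the Shannon entropy of $X$ given $\F_{x_0}$. If $X\ge x_0$, then $X$ is the maximum point of $\tilde h$ on $[x_0,\infty)$, which is $\F_{x_0}$-measurable. So $X$ is determined by $\F_{x_0}$ and $\xi=(x_0-X)_+$. By (\ref{tube}), $\E\xi\le Ce^{-k^\delta}$. Comparison with a geometric law bounds the entropy of $\xi$ by $C\sqrt{\E\xi}$.

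Now (\ref{ST2}) and (\ref{repin}) give
\[
\sum_y(\beta_y-a_y(0))e_y\le Ce^{-k^\delta}+o(1).
\]
The coefficients are nonnegative. They are at least $\frac14$ on $[-k,-3k/4]$ when $k$ and $m'/k$ are large. Let $m'\to\infty$, and sum the resulting bounds over $k$.
\end{proof}

The reflection $\eta_x\to1-\eta_{1-x}$ preserves (A1)-(A3), with the flux $j(1-p)$. It also preserves $\{X=0\}$, with $1-\rho^*$ in place of $\rho^*$. So the analogue of Lemma \ref{Lent} holds on the right, for the reference density $\rho_+$ and conditioning on the sites to the left. By the chain rule and convexity, the relative entropy of $\mu$ with respect to $\nu^*$ is at most the sum of the two series, hence finite. Its restriction to $\{\pm x\ge k\}$ is at most $Ce^{-k^\delta}$. With Pinsker's inequality, this proves the second part of Theorem \ref{th2} for every invariant $\mu$.

We turn to existence. Denote by $P_t$ the semigroup of $\eta(t)$.

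\begin{lemma}\label{Lex}
Let $0\le\rho_-<\rho_+\le1$ and $\eta(0)\in\Omega^*$. Every weak limit point, as $t\to\infty$, of the laws of $\hat\eta(t)$ or of their time averages is carried by $\hat\Omega$ and is invariant for $\hat\eta(t)$.
\end{lemma}

\begin{proof}
A limit point $\mu$ satisfies (\ref{dens}), so $\mu(\Omega^*)=1$ by the Borel-Cantelli lemma. Each inequality $\tilde h(x)\le\tilde h(0)$ is a local event, so $\mu(\hat\Omega)=1$.

Fix $s>0$ and a local function $f$. We claim that
\begin{equation}\label{mount}
\E f(\hat\eta(t+s))-\E f(\hat\eta(t))\to0,\qquad t\to\infty .
\end{equation}
Take large integers $n,N$ and set $t_k=t-2^k$. Let $\eta'$ be the process whose rates are multiplied by $1+\lambda_k$ during $[t_k,t_{k-1}]$, where
\[
\lambda_k=\frac s{N2^{k-1}},\qquad n<k\le n+N .
\]
Then $\eta'(t)$ has the law of $\eta(t+s)$. Let $\eta''$ be the process in which this change is made only for the bonds within distance $A2^k$ of $X(\eta''(t_k))$, with $A$ a large constant. The relative entropy of the path law of $\eta''$ with respect to that of $\eta$ is at most $C\sum_k4^k\lambda_k^2\le Cs^2/N$. So these laws are within $Cs/\sqrt N$ in total variation.

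Consider the event that the shock moves by at most $C_22^k$ over each $[t_k,t_{k-1}]$, and by at most $C_22^n$ over $[t_n,t]$. By Lemma \ref{Lsharp}, for a suitable $C_2$ and large $t$, it fails with probability at most $C\exp(-2^{n\delta})$ for $\eta$ and for $\eta'$. For $\eta''$ we add $Cs/\sqrt N$ to this bound.

Run $\eta'$ and $\eta''$ with common clocks, so that they agree up to time $t_{n+N}$. Suppose that at time $t_k$ they have the same shock position and agree within distance $A2^k$ of it. Except with probability $C\exp(-c2^k)$, at time $t_{k-1}$ they agree within distance $(A-C_3)2^k$ of that point, with $C_3$ independent of $A$. Take $A=2(C_2+C_3)$. On the above event this interval contains both new maximum points of $\tilde h$, which therefore coincide. It also contains their $A2^{k-1}$-neighbourhood. The same reasoning applies on $[t_n,t]$. By induction, the upper limit of the modulus in (\ref{mount}) is at most $C\|f\|_\infty(\exp(-2^{n\delta})+s/\sqrt N)$. This proves the claim.

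Let $f_K(\eta)=f(\tau_y\eta)$, where $y$ is the maximum point of $\tilde h$ on $[-K,K]$. This is a local function, so $P_sf_K$ is continuous. Moreover,
\[
|\E f(\hat\eta(t+s))-\E P_sf_K(\hat\eta(t))|\le2\|f\|_\infty\P(|X_{t+s}-X_t|>K).
\]
By Lemma \ref{Lsharp} and (\ref{mount}), $\int P_sf_K\,d\mu\to\int f\,d\mu$ as $K\to\infty$. Since $f_K(\eta)\to f(\hat\eta)$ on $\Omega^*$, the measure $\mu$ is invariant.
\end{proof}

Uniqueness comes from a zero-one law.

\begin{lemma}\label{L01}
Let $0<\rho_-<\rho_+<1$. If $\lambda\neq0$ is a finite measure with $\lambda P_1\ll\lambda\ll\nu^*$, then $\lambda$ is equivalent to $\nu^*$.
\end{lemma}

\begin{proof}
Let $A$ be the set where the density of $\lambda P_1$ with respect to $\nu^*$ is positive. Add one ring, at a uniform time in $[0,1]$, to the Poisson clock of a bond $b$. The new law of the clocks is absolutely continuous with respect to the old one. If $c_b(\eta(1))>0$, then with positive conditional probability the new ring is accepted and comes after all rings near $b$. Its only effect is then to replace $\eta(1)$ by $\eta(1)^b$. Hence $\eta^b\in A$ for $\nu^*$-almost every $\eta\in A$ with $c_b(\eta)>0$.

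If $x<y$, $\eta_x=1$ and $\eta_y=0$, then $\eta^{\{x,y\}}$ is reached from $\eta$ by nearest neighbour jumps to the right. By (A1),
\[
\nu^*\big(\eta\in A,\ \eta_x=1,\ \eta_y=0,\ \eta^{\{x,y\}}\notin A\big)=0 .
\]
Approximate $A$ by local events and let $y\to+\infty$. It follows that $A$ is almost surely stable under the removal of a particle at $x$. Letting $x\to-\infty$ instead, $A$ is stable under the addition of a particle at $y$. By Kolmogorov's zero-one law, $\nu^*(A)=1$. Thus $\nu^*\ll\lambda P_1\ll\lambda$.
\end{proof}

Let $\mu$ be invariant for $\hat\eta(t)$. We have shown that $\mu\ll\nu^*$, and the translates of $\nu^*$ are equivalent to $\nu^*$. So Lemma \ref{L01} applies to $\lambda=\sum_x2^{-|x|}\tau_x\mu$, and $\mu$ is equivalent to the restriction of $\nu^*$ to $\hat\Omega$. If there were two invariant probability measures, the positive and negative parts of their difference would be invariant, nonzero and mutually singular. This is impossible. Lemma \ref{Lex} and the compactness of $\{0,1\}^\Z$ now give existence and convergence, and Theorem \ref{th2} is proved.

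\section{The invariant measures.}
We now prove Theorem \ref{th1}. The reference density is $\rho=\frac12$, and the weight is $a_x=e^{-|x|/m}$, so that $0\le S\le Cm$.

\begin{lemma}\label{Lconc}
Let $\mu$ be an extremal invariant measure. There are constants $\rho_-\le\rho_+$ which are $\mu$-almost surely the asymptotic densities. Uniformly in $x$,
\begin{equation}\label{between}
\mu\big(\rho_--Cn^{-\delta}\le\bar\eta_x^n\le\rho_++Cn^{-\delta}\big)\ge1-Ce^{-n^\delta}.
\end{equation}
\end{lemma}

\begin{proof}
Use stationarity, Lemma \ref{LHL} with $t=T=n^{1+\delta_0/2}$, and the bound $(\HL_Tf)''\le C/T$. On a given interval of length $2n$, the height is then within $Cn^{1-\delta}$ of a concave function, except with probability $Ce^{-n^\delta}$.

Fix $y$, and let $A(n)$ be the average of $\eta$ on $(y,y+n]$. We get $A(n)\le A(n')+Cn^{-\delta}$ for $n\le n'\le2n$. By summation over dyadic scales, this holds for all $n'\ge n$ with probability at least $1-Ce^{-n^\delta}$. So $A(n)$ converges almost surely to a limit $\rho_+$, and the upper bound in (\ref{between}) follows. The averages on $(y-n,y]$ give $\rho_-$ and the lower bound. In particular $\rho_-\le\rho_+$. These limits are conserved by the dynamics, hence constant by extremality.
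\end{proof}

\begin{lemma}\label{Lhom}
If $\rho_-=\rho_+=p$ in Lemma \ref{Lconc}, then $\mu=\nu_p$.
\end{lemma}

\begin{proof}
Start the process from $\mu$. By (\ref{between}), $o_\ell:=\sup_x\int(\bar\eta_x^\ell-p)^2d\mu\to0$. Since $\sum_z(a_{z+1}-a_z)=0$, we may subtract $Q(p)$ from $\W_z$ in (\ref{bal}). By (\ref{flux1}) and the continuity of $Q$ on $[0,1]$,
\[
|\W_z-Q(p)|\le\eps+C_\eps\big((q_z-p)^2+\omega_z^2+D_z\big).
\]
Apply Lemma \ref{Losc}, with $m$ large compared with $C_\eps\ell^2$. Then
\[
\limsup_{M\to\infty}\frac1T\int_0^T\sum_xa_x\E\,d_x\,dt\le C\eps+C_\eps\Big(o_\ell+\frac1\ell\Big)+\frac{Cm}T .
\]
The right side is made arbitrarily small by choosing $\eps$, $\ell$, $m$ and $T$ in this order.

Fix $x$ and $\ell'$. By (\ref{block}), lower semicontinuity and stationarity, it follows that $\int(p_x-p)^2d\mu\le2o_{\ell'}$. Letting $\ell'\to\infty$ gives $p_x=p$ almost surely for all $x$. Thus $\mu=\nu_p$.
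\end{proof}

The blocking measures need one more estimate.

\begin{lemma}\label{Lcur}
For every initial law and all large $T$,
\[
\frac1T\int_0^T\sum_xe^{-|x|/T}\big(c\,\P(\eta_x(t)\ne\eta_{x+1}(t))-\E J_x(\eta(t))\big)dt\le C .
\]
\end{lemma}

\begin{proof}
Let $\Lambda$ be an interval of $\ell$ sites containing $0$, $1$ and the sites on which $J_0$ depends. Let $J^{(i)}$ be the average of $J_0$ over the configurations with $i$ particles in $\Lambda$. Then $J^{(0)}=J^{(\ell)}=0$, and
\[
j(p)=\sum_i\binom\ell ip^i(1-p)^{\ell-i}J^{(i)} .
\]
By (A3), the polynomial $j(p)/(p(1-p))$ is positive on $[0,1]$. The Bernstein coefficients of such a polynomial are positive in all sufficiently high degrees, since they approximate its values uniformly. So we can fix $\ell$ with $J^{(i)}>0$ for $0<i<\ell$. Increasing $r$ does not change the process, and we take $r\ge\ell$.

Let $\kappa$ be the law of $\eta$ on $x+\Lambda$, let $A$ be the probability that $\eta$ is not constant there, and set $D=\sum_{v\in x+\Lambda}\E\,d_v$. By (A1) and Jensen's inequality,
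\[
\big(\sqrt{\kappa(\xi)}-\sqrt{\kappa(\xi')}\big)^2\le CD
\]
if the patterns $\xi$ and $\xi'$ differ by a nearest neighbour exchange. The bound extends to all $\xi,\xi'$ with the same number of particles, and gives $|\kappa(\xi)-\kappa(\xi')|\le C\sqrt{AD}$. Therefore
\[
\E J_x\ge2cA-C\sqrt{AD}\ge cA-CD .
\]
On the other hand $|\W_z|\le C(1+D_z)$. So (\ref{bal}) with $m=T$ gives $\int_0^T\sum_xa_x\E\,d_x\,dt\le CT$. Combine the two bounds and let $M\to\infty$.
\end{proof}

To construct $\pi_0$, start from the configuration $\eta_x=1_{\{x>0\}}$, for which $(\rho_-,\rho_+)=(0,1)$. It has the largest height in $\Omega_0$, so
\[
\int_0^T\E J_x\,dt=\E\big(h(x,T)-h(x,0)\big)\le0 .
\]
Let $\mu$ be a limit point of the time averaged laws of $\hat\eta(t)$. It is invariant for $\hat\eta(t)$ by Lemma \ref{Lex}. By Lemma \ref{Lsharp}, $|X_t|\le Ct$ with probability tending to one. So Lemma \ref{Lcur} gives $\sum_y\mu(\eta_y\ne\eta_{y+1})<\infty$, and $\mu$ is carried by $\bigcup_n\Omega_n$. Each configuration of this set has exactly one translate in $\Omega_0$, and passing to this translate commutes with the dynamics. The image of $\mu$ is thus an invariant measure $\pi_0$ on $\Omega_0$.

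By (A1), the step configuration can be reached from every state of the countable set $\Omega_0$. Hence $\pi_0$ is unique. Its translates are the measures $\pi_n$.

It remains to identify an extremal invariant measure $\mu$. By Lemmas \ref{Lconc} and \ref{Lhom}, we may assume $\rho_-<\rho_+$. The image of $\mu$ under $\eta\mapsto\hat\eta$ is invariant for $\hat\eta(t)$. The law of $X_t$ does not depend on $t$, so (\ref{tube}) forces $\sigma=0$, i.e. $j(\rho_-)=j(\rho_+)$. By (A3), two cases remain.

Suppose $0<\rho_-<\rho_+<1$. By Theorem \ref{th2}, $\mu\ll\nu^*$. The positive and negative parts of $\mu-\tau_1\mu$ are invariant, absolutely continuous with respect to $\nu^*$, mutually singular and of equal mass. By Lemma \ref{L01} they vanish. But then the law of $X$ under $\mu$ is a translation invariant probability measure on $\Z$, which is impossible.

Suppose $(\rho_-,\rho_+)=(0,1)$. Since $\mathcal L\eta_x=J_{x-1}-J_x$, the mean of $J_x$ does not depend on $x$. It is zero, because $|J_x|\le C\sum_{|y-x|\le R}\eta_y$ and $\rho_-=0$. Lemma \ref{Lcur} gives $\sum_x\mu(\eta_x\ne\eta_{x+1})<\infty$. So $\mu$ is carried by $\bigcup_n\Omega_n$, and by extremality it is one of the $\pi_n$.

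Conversely, every invariant measure is a mixture of extremal ones, and the measures $\nu_p$ and $\pi_n$ are carried by pairwise disjoint sets. Hence each of them is extremal, and Theorem \ref{th1} is proved.

\end{document}
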